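# Maximal modification algebras exist for klt threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iyama and Wemyss conjectured that every affine Gorenstein threefold with canonical singularities has a maximal modification algebra, the noncommutative analogue of a minimal model. We prove this, more generally for all affine threefolds of klt type, by showing that modifying modules satisfy the ascending chain condition. At a klt point we bound the number of their indecomposable summands. Existence fails for the cone over a Kummer quartic, which is log canonical, and for some isolated Gorenstein singularities.

## 1. Introduction

We work over $\mathbb C$. Let $A$ be a Cohen–Macaulay normal domain. Following [IW1], a finitely generated reflexive $A$-module $M$ is *modifying* if $\operatorname{End}_A(M)$ is a maximal Cohen–Macaulay module. It is *maximal modifying* if, in addition, $N\in\operatorname{add}M$ whenever $M\oplus N$ is modifying. In that case $\operatorname{End}_A(M)$ is a *maximal modification algebra* (MMA).

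A modifying module that is not maximal can be enlarged. The difficulty is to show that this process stops.

**Conjecture** (Iyama–Wemyss [IW2, Conjecture 1.8(1)]). *If $\operatorname{Spec}A$ is a Gorenstein threefold with canonical singularities, then $A$ has an MMA.*

Hirano [Hi, Conjecture 1.5] extends the conjecture to all canonical threefolds and to their completed local rings.

### Previous results

MMAs were known to exist in the following cases.

- Gorenstein threefolds whose $\mathbb Q$-factorial terminalizations have fibres of dimension at most one. This is [IW2, Theorem 1.9], based on [V1].
- Rings with a noncommutative crepant resolution. Examples are quotient singularities, Gorenstein toric threefolds [Br] and anticanonical cones over del Pezzo surfaces [V2].
- Terminal threefolds of index two, by recent work of Hirano [Hi].

The problem was open even for terminal singularities of higher index. It cannot be solved in general by tilting on a minimal model, because a crepant resolution need not carry a tilting complex (Dao's example; see [V3, §2]).

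### New results

A normal variety $X$ is of *klt type* if $(X,\Delta)$ is klt for some effective $\mathbb Q$-divisor $\Delta$. Canonical implies klt, and klt implies klt type.

**Theorem A.** *Let $X=\operatorname{Spec}A$ be a threefold of klt type. Every chain*
$$\operatorname{add}M_1\subseteq\operatorname{add}M_2\subseteq\cdots$$
*with all $M_i$ modifying is eventually constant. Hence every modifying module is a summand of a maximal one, and $A$ has an MMA. If $X$ is klt, the lengths of strictly increasing chains are bounded.*

**Theorem B.** *Let $x$ be a closed point of a klt threefold $X$. There is a constant $b$ such that every modifying $\widehat{\mathcal O}_{X,x}$-module has at most $b$ non-isomorphic indecomposable summands. In particular, $\widehat{\mathcal O}_{X,x}$ has an MMA.*

These theorems prove the conjecture above and both parts of Hirano's extension. The singularities need not be isolated.

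A maximal Cohen–Macaulay module with $\operatorname{Ext}^1(M,M)=0$ is modifying by the depth lemma. So Theorem B also shows that every rigid subcategory of $\operatorname{CM}\widehat{\mathcal O}_{X,x}$ has finitely many indecomposables. This applies to every 2-cluster tilting subcategory.

The klt hypothesis cannot be weakened to log canonical, nor replaced by isolatedness.

**Theorem C.** *The affine cone over a Kummer quartic surface has no MMA. There is also an affine Gorenstein threefold with one singular point and no MMA.*

We make no claim about derived equivalences between MMAs and terminalizations, or about dimensions above three.

### Method and credit

The starting point is an idea of Iyama and Reiten [IR, §8]. In dimension three, the depth of $\operatorname{End}(M)$ forces an $\operatorname{Ext}^1$ group to vanish over a nonsingular algebra with the same reflexive modules. The summands of $M$ can then be counted in the Grothendieck group of that algebra.

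Such an algebra need not exist, so we transport the vanishing to the exceptional divisor of a blow-up. We extend $M$ across this divisor by elementary modifications, following Langton [La] and the optimal extensions of Chen and Sun [CS]; see also [OT] for a valuative version. The depth condition then has two consequences:

1. the Harder–Narasimhan factors on the divisor are rigid;
2. the extension is again modifying at every point.

We count rigid bundles with arguments of Mukai and Kuleshov–Orlov [KO] and of Happel–Ringel [HR]. The second consequence permits an induction, which ends at quotient singularities, where the argument of [IR] applies directly. A link between noncommutative crepant resolutions and exceptional bundles is established for del Pezzo cones in [NV].

## 2. Counting simple modules

Let $\Lambda$ be an algebra that is finite over a complete noetherian local ring. Write $n(\Lambda)$ for its number of simple modules, which is the rank of $K_0(\operatorname{proj}\Lambda)$.

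This number is a derived invariant. It does not increase on passing to a quotient or to a corner $e\Lambda e$, and it is unchanged modulo an ideal contained in the radical. By Krull–Schmidt, $n(\operatorname{End}M)$ counts the non-isomorphic indecomposable summands of $M$.

A module $T$ is *partial tilting* if $\operatorname{pd}T\le1$ and $\operatorname{Ext}^1(T,T)=0$. It is then a summand of a tilting module [IR, Lemma 2.8], so
$$n(\operatorname{End}_\Lambda T)\le n(\Lambda).\tag{1}$$

**Lemma 2.1.** *Let $\phi_i:B_i\to C$ $(i=1,2)$ be homomorphisms of finite-dimensional algebras with $\phi_1(B_1)+\phi_2(B_2)=C$. Put $B=B_1\times_CB_2$. Then $K_0(B)\to K_0(B_1)\oplus K_0(B_2)$ is injective.*

*Proof.* After passing to matrix algebras, it suffices to consider idempotents $e,e'\in B$ with $eB_i\cong e'B_i$ for both $i$, and to show $eB\cong e'B$.

Choose isomorphisms $x_i\in e'B_ie$ and put $c=\phi_2(x_2)^{-1}\phi_1(x_1)\in(eCe)^\times$. The groups $(eB_2e)^\times$ and $(eB_1e)^\times$ act on $(eCe)^\times$ from the left and from the right. The tangent space to the double coset of $c$ is
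$$\phi_2(x_2)^{-1}\bigl(\phi_2(e'B_2e')+\phi_1(e'B_1e')\bigr)\phi_1(x_1)=eCe .$$
So this double coset is open, and likewise that of $e$ is open. Since $(eCe)^\times$ is irreducible, they coincide.

Thus $c=\phi_2(h_2)\phi_1(h_1)^{-1}$ with $h_i\in(eB_ie)^\times$. The pair $(x_1h_1,x_2h_2)\in e'Be$ is the required isomorphism. ∎

**Lemma 2.2.** *Let $\mathcal C$ be a coherent sheaf of algebras on a projective $\mathbb C$-scheme with $H^1(\mathcal C)=0$. If $\mathcal I$ is a coherent ideal of square zero, then $n(H^0(\mathcal C))\le n(H^0(\mathcal C/\mathcal I))$.*

*Proof.* Put $B=H^0(\mathcal C/\mathcal I)$. The connecting map $\delta:B\to H^1(\mathcal I)$ is a surjective derivation, and its kernel is $H^0(\mathcal C)/H^0(\mathcal I)$.

Apply Lemma 2.1 to the maps $b\mapsto(b,0)$ and $b\mapsto(b,\delta b)$ from $B$ to the trivial extension $B\ltimes H^1(\mathcal I)$. Their fibre product is $\ker\delta$, and both projections are the inclusion. Hence $K_0(\ker\delta)\to K_0(B)$ is injective. Finally, $H^0(\mathcal I)$ is nilpotent. ∎

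## 3. Local pairs and the regular case

A *local pair* $(R,G)$ consists of a three-dimensional complete noetherian normal local $\mathbb C$-algebra $(R,\mathfrak m)$ with residue field $\mathbb C$, and a finite group $G$ acting by $\mathbb C$-algebra automorphisms. The action need not be faithful.

A finitely generated reflexive $G$-equivariant module $M$ is *modifying for $(R,G)$* if $\operatorname{End}_R(M)^G$ is maximal Cohen–Macaulay over $R^G$. Define
$$b(R,G)=\sup\{\,n(\operatorname{End}_R(M)^G): M\text{ modifying for }(R,G)\,\}.$$

Suppose a normal subgroup $\Gamma\subset G$ acts freely in codimension one. Galois descent over the free locus identifies $G$-equivariant reflexive $R$-modules with $G/\Gamma$-equivariant reflexive $R^\Gamma$-modules. Therefore
$$b(R,G)=b(R^\Gamma,G/\Gamma).\tag{2}$$

Part (a) of the next lemma is the argument of [IR, 8.5–8.7].

**Lemma 3.1.** *Suppose $R$ is regular.*

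(a) *$b(R,G)$ is at most the number of irreducible representations of $G$.*

(b) *If $G$ fixes a nonzero vector of $\mathfrak m/\mathfrak m^2$, every modifying module for $(R,G)$ is free over $R$.*

*Proof.* Let $M$ be modifying and let $\Pi=R*G$ be the skew group ring. A $\Pi$-module is projective if it is free over $R$. Since $M$ is reflexive, it is locally free on the punctured spectrum, and it has a $\Pi$-projective resolution
$$0\to P_1\xrightarrow{d}P_0\to M\to0.$$
Consider the exact sequence
$$0\to\operatorname{End}_\Pi M\to\operatorname{Hom}_\Pi(P_0,M)\to\operatorname{Hom}_\Pi(P_1,M)\to\operatorname{Ext}^1_\Pi(M,M)\to0 .$$
The first three terms have depth at least $3,2,2$, and the last has finite length. By the depth lemma the last term vanishes. Now (1) gives (a).

For (b), choose coordinates in which $G$ acts linearly, fixes one coordinate $z$, and preserves the span of the other two. Write $P_i=R\otimes U_i$ with $U_i$ a representation of $G$.

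The derivation $\partial=\partial/\partial z$ commutes with $G$, so the matrix $\partial d$ is equivariant. Since $\operatorname{Ext}^1_\Pi(M,M)=0$, we have $\partial d=\alpha d+d\beta$ with $\alpha\in\operatorname{End}P_0$ and $\beta\in\operatorname{End}P_1$. The operator $\nabla=\partial-\beta^*$ on $P_1^*$ then satisfies
$$\nabla(d^*u)=d^*(\partial u+\alpha^*u).$$
So $\nabla$ acts on the finite-dimensional space $\operatorname{coker}d^*=\operatorname{Ext}^1_R(M,R)$, and $[\nabla,z]=1$ there. Taking traces shows that this space is zero. Hence $d$ splits and $M$ is free. ∎

## 4. Fano filtrations

**Definition.** A *Fano filtration* of $(R,G)$ is a decreasing multiplicative filtration by $G$-stable ideals $I_k$, with $I_k=R$ for $k\le0$ and $I_1=\mathfrak m$, such that

- $\mathcal R=\bigoplus_{k\in\mathbb Z}I_kt^{-k}$ is a finitely generated $R$-algebra;
- $S=\mathcal R/t\mathcal R$ is a three-dimensional normal Gorenstein domain with rational singularities.

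Fix such a filtration throughout §§4–5, and put $\deg t=-1$. Since $S$ has rational singularities, $\omega_S\cong S(a)$ with $a\le-1$ [Wa].

For $\ell\ge1$ we also use $\mathcal R[\tau]$, where $\tau^\ell=t$. We grade it by multiplying the degrees in $\mathcal R$ by $\ell$, so that $\deg\tau=-1$. It is normal, because its quotient by $\tau$ is $S$ and its localization at $\tau$ is $R[\tau^{\pm1}]$.

### 4.1. The blow-up

The scheme $Y=\operatorname{Proj}\mathcal R^G_{\ge0}$ is projective over $R^G$. It is covered by charts $D_+(h)$, where $h=\tilde ht^{-d}\in\mathcal R^G$ and $d>0$. On such a chart $t^d=\tilde h/h$. Consequently:

- the closed fibre of $Y$ is, as a set, $E=\operatorname{Proj}S^G$;
- $Y\setminus E$ is the punctured spectrum $U$ of $R^G$;
- the inclusion $j:U\to Y$ is affine.

A finitely generated graded equivariant $\mathcal R[\tau]$-module $L$ defines coherent sheaves $L_{[k]}$ on $Y$ by
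$$\Gamma(D_+(h),L_{[k]})=(L_h)_k^G.$$
Each functor $L\mapsto L_{[k]}$ is exact.

### 4.2. Local models

Fix a finite cover of $Y$ by such charts. For one of them put
$$T=\mathcal R[\tau]/(h-1),\qquad H=\mu_{\ell d}\times G,$$
where $\mu_{\ell d}$ acts through the grading.

Adjoining an $\ell d$-th root $s$ of $h$ to $\mathcal R[\tau]_h$ gives the finite étale extension $T[s^{\pm1}]$. Hence $T$ is normal. For the same reason, the functor $L\mapsto L/(h-1)L$ on graded modules is exact, preserves reflexivity, and commutes with Hom. Moreover,
$$\Gamma(D_+(h),L_{[0]})=(L/(h-1)L)^H.\tag{3}$$

The surface $\operatorname{Spec}T/\tau T=\operatorname{Spec}S/(h-1)$ has Gorenstein rational singularities, since its product with $\mathbb G_m$ is étale over $\operatorname{Spec}S$. So it has at most Du Val singularities.

For each closed point $y\in E$, choose a chart containing it and a maximal ideal $\mathfrak n\subset T$ above it. The *local model* at $y$ is the local pair
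$$(R_{y,\ell},G_{y,\ell})=(\widehat T_{\mathfrak n},\operatorname{Stab}_H\mathfrak n).$$
The element $\tau\in R_{y,\ell}$ is semi-invariant, and $R_{y,\ell}/(\tau)$ is a regular or Du Val surface germ.

Consider the points of the surfaces $\operatorname{Spec}S/(h-1)$ that are singular, or whose stabilizer in $\mu_d\times G$ fixes no nonzero cotangent vector. Let $\Sigma\subset E$ be their image. A smooth point of the second kind is an isolated fixed point of a subgroup, so $\Sigma$ is finite. **For $y\notin\Sigma$, Lemma 3.1(b) applies to the local model.**

### 4.3. The exceptional surface as a smooth stack

The proper Deligne–Mumford stack $[(\operatorname{Spec}S\setminus\{0\})/(\mathbb G_m\times G)]$ has only Du Val singularities. Let $\mathcal E$ be its canonical smooth stack [Vi]. Étale locally, this replaces $\mathbb A^2/\Gamma$ by $[\mathbb A^2/\Gamma]$ and changes nothing elsewhere. Its coarse space is $E$.

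Reflexive graded equivariant $S$-modules correspond to vector bundles on $\mathcal E$. Pushforward to $E$ is exact. So if $Q,Q'$ correspond to $V,V'$, then
$$H^p(E,\operatorname{Hom}_S(Q,Q')_{[0]})=\operatorname{Ext}^p_{\mathcal E}(V,V').\tag{4}$$

Choose a finite surjection $q:\widetilde E\to\mathcal E$ from a normal projective surface [LMB, 16.6]. It is flat, since $\widetilde E$ is Cohen–Macaulay and $\mathcal E$ is smooth. The degree and Hilbert polynomial of $q^*F$, taken with respect to $q^*\mathcal O(1)$, define slope stability and Gieseker stability for sheaves $F$ on $\mathcal E$. Harder–Narasimhan (HN) filtrations exist by the usual argument [HL, §§1.3, 1.6].

Normalize the slope by $\mu(\mathcal O(1))=1$. Then
$$\mu(\omega_{\mathcal E})=a\le-1.\tag{5}$$
Slopes and slope HN filtrations also make sense for torsion-free graded equivariant $S$-modules, since they depend only on what happens in codimension one.

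Serre duality holds on $\mathcal E$ [Ni]. By Riemann–Roch [To], the Euler form $\chi$ on $K_0(\mathcal E)$ factors through the cohomology of the inertia stack. It therefore has finite rank, which we call $\rho$.

**Lemma 4.1.** *If $V$ is a slope semistable bundle on $\mathcal E$ with $\operatorname{Ext}^1(V,V)=0$, then $n(\operatorname{End}V)\le\rho$.*

*Proof.* Let $\mathcal T$ be the class of torsion-free slope semistable sheaves of slope $\mu(V)$, together with $0$. By (5) and Serre duality, $\operatorname{Ext}^2$ vanishes between objects of $\mathcal T$. Call $F$ *rigid* if $\operatorname{Ext}^1(F,F)=0$.

*Step 1: the Gieseker factors.* Let $F\in\mathcal T$ be rigid. Write $0=F_0\subset\dots\subset F_m=F$ for its Gieseker HN filtration and $K_i=F_i/F_{i-1}$. All $F_j/F_i$ lie in $\mathcal T$.

The vanishing of $\operatorname{Ext}^2$ gives $\operatorname{Ext}^1(F_i,F/F_j)=0$ for all $i,j$. For $i\le j$ we have $\operatorname{Hom}(K_i,F/F_j)=0$ and $\operatorname{Hom}(F_{i-1},F/F_{j-1})=0$. Hence
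$$\operatorname{Ext}^1(K_i,K_j)\hookrightarrow\operatorname{Ext}^1(K_i,F/F_{j-1})\hookrightarrow\operatorname{Ext}^1(F_i,F/F_{j-1})=0.$$
In the same way, $F/F_1$ is rigid.

*Step 2: a rigid $F\in\mathcal T$ is determined by its factors.* By induction on $m$, they determine $F'=F/F_1$. Let $\xi\in\operatorname{Ext}^1(F',K_1)$ be the class of $F$.

Since $F$ is rigid, $\operatorname{End}F'=\operatorname{Hom}(F,F')$ surjects onto $\operatorname{Ext}^1(F,K_1)$. It follows that
$$\operatorname{Ext}^1(F',K_1)=\operatorname{End}(K_1)\,\xi+\xi\operatorname{End}(F').$$
So the orbit of $\xi$ under $\operatorname{Aut}K_1\times\operatorname{Aut}F'$ is open. There is at most one open orbit.

*Step 3: the indecomposable summands of the $K_i$ have independent numerical classes.* The Gieseker semistable sheaves with the reduced Hilbert polynomial of $K_i$ form an abelian category of finite length. It is contained in $\mathcal T$ and closed under extensions.

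Let $f:P\to P'$ be a nonzero map between indecomposable summands of $K_i$, with image $I$ and cokernel $C$. The extension $0\to I\to P'\to C\to0$ lifts to an extension $0\to P\to D\to C\to0$, because $\operatorname{Ext}^2(C,\ker f)=0$. The resulting sequence
$$0\to P\to I\oplus D\to P'\to0$$
splits by Step 1. By Krull–Schmidt, $I\cong P$ or $I\cong P'$. So $f$ is injective or surjective.

In particular $\operatorname{End}P=\mathbb C$. There is also no cycle of nonzero non-isomorphisms among these summands. Such a cycle would contain a proper surjection followed by a proper injection, and their composite would be nonzero and neither injective nor surjective.

Together with Step 1, this shows that the Euler matrix of the distinct indecomposable summands of $\bigoplus K_i$ is unitriangular in a suitable order.

*Conclusion.* Take $F=V$. If $V',V''\in\operatorname{add}V$ have the same numerical class, they have isomorphic Gieseker factors by Step 3. They are then isomorphic by Step 2. Hence the distinct indecomposable summands of $V$ have linearly independent numerical classes. ∎

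## 5. The blow-up inequality

**Theorem 5.1.** *For every Fano filtration of $(R,G)$,*
$$b(R,G)\le\rho^2+\max_{1\le\ell\le\rho}\ \sum_{y\in\Sigma}b(R_{y,\ell},G_{y,\ell}).$$

*Proof.* Let $M\ne0$ be modifying for $(R,G)$, and put $\Lambda=\operatorname{End}_R(M)^G$.

**Step 1: choosing a lattice.** A *lattice* is a finitely generated reflexive graded $G$-stable $\mathcal R$-submodule $\mathcal M\subset M[t^{\pm1}]$ with $\mathcal M[t^{-1}]=M[t^{\pm1}]$. The reflexive hull of $\mathcal RM$ is one.

For any lattice, $F=\mathcal M/t\mathcal M$ is torsion-free over $S$, of the same rank as $M$. The preimage in $\mathcal M$ of a saturated graded equivariant submodule of $F$ is again a lattice. Indeed, the quotient of $\mathcal M$ by this preimage has no associated prime other than the height-one prime $(t)$.

We claim that some lattice satisfies
$$\mu_{\max}(F)-\mu_{\min}(F)<1.\tag{6}$$
We argue as in [CS]. Suppose (6) fails. Let $F'\subset F$ be the maximal destabilizing submodule and $\mathcal M'$ its preimage. There is an exact sequence
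$$0\to(F/F')(1)\to\mathcal M'/t\mathcal M'\to F'\to0.$$
All HN slopes of the middle term are at least $\mu_{\min}(F)+1$ and strictly less than $\mu_{\max}(F)+1$. So the difference in (6) has strictly decreased. Slopes of sheaves of bounded rank lie in a discrete subgroup of $\mathbb Q$, so the process stops.

Fix a lattice satisfying (6). Write its HN filtration as $F=F^0\supset\dots\supset F^\ell=0$. Put $Q_i=F^i/F^{i+1}$ for $0\le i<\ell$, and extend to all $i\in\mathbb Z$ by $Q_{i+\ell}=Q_i(1)$.

Let $V_i$ be the semistable bundle on $\mathcal E$ corresponding to $Q_i^{**}$. By (6), its slope $\mu_i$ satisfies
$$\mu_i<\mu_{i+1},\qquad\mu_{i+\ell}=\mu_i+1\qquad(i\in\mathbb Z).\tag{7}$$

**Step 2: a filtered sheaf of algebras.** Let $\mathcal M^i\subset\mathcal M$ be the preimage of $F^i$, so that $\mathcal M^\ell=t\mathcal M$. With $\tau^\ell=t$, put
$$\mathcal N=\bigoplus_{i=0}^{\ell-1}\mathcal M^i\tau^{-i}\subset M[\tau^{\pm1}].$$
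This is a graded equivariant $\mathcal R[\tau]$-module. It is reflexive over $\mathcal R$, hence over $\mathcal R[\tau]$. We have $\mathcal N/\tau\mathcal N=\bigoplus_{i=0}^{\ell-1}Q_i\tau^{-i}$.

Put $L=\operatorname{End}_{\mathcal R[\tau]}(\mathcal N)$ and $\mathcal A_k=L_{[k]}$. Multiplication by $\tau$ gives inclusions $\mathcal A_{k+1}\subset\mathcal A_k$, and
$$\mathcal A_k\mathcal A_{k'}\subset\mathcal A_{k+k'},\qquad\bigcup_k\mathcal A_k=j_*(\widetilde\Lambda|_U).$$

Put $\overline L=\operatorname{End}_S((\mathcal N/\tau\mathcal N)^{**})$. The natural map $L/\tau L\to\overline L$ is injective, and it is bijective wherever $\mathcal N$ is locally free. This includes all primes of $S$ of height at most one, because there $\mathcal R[\tau]$ is regular of dimension at most two. Hence the inclusions
$$\mathcal B_k:=\mathcal A_k/\mathcal A_{k+1}\ \subset\ \overline{\mathcal B}_k:=\overline L_{[k]}$$
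have cokernels of finite length. By (4),
$$H^p(E,\overline{\mathcal B}_k)=\bigoplus_{i=0}^{\ell-1}\operatorname{Ext}^p(V_i,V_{i+k}).\tag{8}$$

**Step 3: vanishing.** Let $Z\subset E$ be a finite set of closed points, possibly empty. Maps of bundles on $\mathcal E$ extend across finite sets. So semistability and (7) give
$$H^0(Y\setminus Z,\mathcal B_k)=0\qquad(k<0).$$
Thus, for $k\le0$, the map $H^p(Y\setminus Z,\mathcal A_k)\to H^p(Y\setminus Z,\mathcal A_{k-1})$ is bijective for $p=0$ and injective for $p=1$.

The direct limit of these groups is $H^p(U,\widetilde\Lambda)$. Since $\Lambda$ has depth three, this limit is $\Lambda$ for $p=0$ and zero for $p=1$. Therefore
$$H^0(Y,\mathcal A_0)=\Lambda,\qquad H^1(Y\setminus Z,\mathcal A_k)=0\quad(k\le0).\tag{9}$$

If $k>-\ell$, then $\mu_{i+k}>\mu_i-1\ge\mu(V_i\otimes\omega_{\mathcal E})$ by (5) and (7). Serre duality and (8) give $H^2(\mathcal B_k)=H^2(\overline{\mathcal B}_k)=0$.

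By Serre vanishing, $\mathcal A_k$ has no higher cohomology for $k\gg0$. Descending induction now gives
$$H^2(Y,\mathcal A_k)=0\qquad(k>-\ell).\tag{10}$$
Combining (9) and (10), we obtain
$$H^1(\mathcal B_k)=0\quad(-\ell<k\le0),\qquad H^1(\mathcal A_0/\mathcal A_k)=0\quad(k\ge1).\tag{11}$$

**Step 4: the bundles $V_i$.** The group $H^1(\overline{\mathcal B}_k)$ is a quotient of $H^1(\mathcal B_k)$. So (8) and (11) show that $\operatorname{Ext}^1(V_i,V_{i'})=0$ for $0\le i'\le i<\ell$.

The corresponding $\operatorname{Ext}^2$ groups vanish by Step 3, and $\operatorname{Hom}(V_i,V_{i'})=0$ for $i'<i$. The Euler matrix of $V_0,\dots,V_{\ell-1}$ is therefore triangular with positive diagonal. Using also Lemma 4.1, we get
$$\ell\le\rho,\qquad n(H^0(\overline{\mathcal B}_0))=\sum_{i=0}^{\ell-1}n(\operatorname{End}V_i)\le\rho^2.\tag{12}$$

**Step 5: the extension is locally modifying.** Let $y\in E$ be a closed point. In the exact sequence
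$$H^1(Y\setminus\{y\},\mathcal A_0)\to H^2_y(\mathcal A_0)\to H^2(Y,\mathcal A_0),$$
the outer terms vanish by (9) and (10). So $H^2_y(\mathcal A_0)=0$.

Let $N_y$ be the completion of $\mathcal N/(h-1)\mathcal N$ at the ideal $\mathfrak n$ chosen in §4.2. It is reflexive. The group $H$ permutes the maximal ideals above $y$ transitively, so (3) gives
$$\widehat{\mathcal A}_{0,y}=\operatorname{End}_{R_{y,\ell}}(N_y)^{G_{y,\ell}}.$$
This algebra has depth at least two by reflexivity, hence depth three. Thus $N_y$ is modifying for the local model, and
$$n(\widehat{\mathcal A}_{0,y})\le b(R_{y,\ell},G_{y,\ell}).\tag{13}$$

If $y\notin\Sigma$, then $N_y$ is free by Lemma 3.1(b). Therefore $\overline{\mathcal B}_0/\mathcal B_0$ is supported on $\Sigma$.

**Step 6: counting.** The module $\bigoplus_{k\ge0}H^0(\mathcal A_k)$ is finitely generated over $\mathcal R^G_{\ge0}$. So for $k\gg0$ we have $H^0(\mathcal A_k)\subset\mathfrak m^G\Lambda$, and also $H^1(\mathcal A_k)=0$. For such $k$,
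$$n(\Lambda)=n(H^0(\mathcal A_0/\mathcal A_k)).$$
For $k\ge1$ the ideal $\mathcal B_k\subset\mathcal A_0/\mathcal A_{k+1}$ has square zero. Repeated use of Lemma 2.2 and (11) gives
$$n(\Lambda)\le n(H^0(\mathcal B_0)).$$

Let $\mathfrak a\subset\mathcal O_E$ be the annihilator of $\overline{\mathcal B}_0/\mathcal B_0$, and put $\mathcal J=\mathfrak a\overline{\mathcal B}_0$. This is an ideal of both $\mathcal B_0$ and $\overline{\mathcal B}_0$, and both quotients are supported on $\Sigma$. Consider
$$0\to\mathcal B_0\to\overline{\mathcal B}_0\oplus\mathcal B_0/\mathcal J\to\overline{\mathcal B}_0/\mathcal J\to0.$$
It remains exact on global sections because $H^1(\mathcal B_0)=0$. Lemma 2.1 therefore gives
$$n(H^0(\mathcal B_0))\le n(H^0(\overline{\mathcal B}_0))+n(H^0(\mathcal B_0/\mathcal J)).$$
The last algebra is a quotient of $\prod_{y\in\Sigma}\widehat{\mathcal A}_{0,y}$. Now (12) and (13) finish the proof. ∎

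## 6. Proof of Theorem B

We first treat a class of local pairs that contains all local models.

**Proposition 6.1.** *Let $(R,G)$ be a local pair with a semi-invariant element $z\in\mathfrak m$ such that $R/(z)$ is a regular or Du Val surface germ. Then $b(R,G)<\infty$.*

*Proof.* We use induction on the Tjurina number $m$ of $R/(z)$. If $m=0$, then $R$ is regular and Lemma 3.1 applies. Assume $m>0$.

*An equivariant equation.* Write $R/(z)=\mathbb C[[u,v]]^\Gamma$ with $\Gamma\subset\mathrm{SL}_2$ finite. Automorphisms lift to the universal cover of the punctured spectrum. So an extension $\widetilde G$ of $G$ by $\Gamma$ acts on $\mathbb C[[u,v]]$, and we may linearize this action. Then
$$\mathbb C[u,v]^\Gamma=\mathbb C[x_1,x_2,x_3]/(f).$$
Here the $x_i$ have positive weights $w_i$, the group $G$ acts linearly on them preserving weights, and $f$ is semi-invariant and weighted homogeneous, say of degree $d$.

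We have $\sum w_i=d+2$, so the Milnor algebra of $f$ has top degree $3d-2\sum w_i<d$. Choose a graded $G$-stable complement $W$ to the Jacobian ideal in $\mathbb C[x]$. It has a homogeneous basis $g_1,\dots,g_m$ with $\deg g_i<d$.

Lifting the $x_i$ and $f$ equivariantly gives $R=\mathbb C[[x,z]]/(\Phi)$, with $\Phi$ semi-invariant and $\Phi\equiv f \bmod z$. We may arrange that
$$\Phi=f+\sum_i a_i(z)g_i,\qquad a_i\in z\mathbb C[[z]].$$
To see this, treat $k=1,2,\dots$ in turn. Write the coefficient of $z^k$ as $\xi(f)+g$, with $g\in W$ and $\xi$ a derivation of $\mathbb C[[x]]$. By averaging, take $z^k\xi$ to be $G$-invariant. The equivariant substitution $x_i\mapsto x_i-z^k\xi(x_i)$ removes $z^k\xi(f)$ modulo $z^{k+1}$. These substitutions converge $z$-adically.

If all $a_i$ vanish, then $R=\mathbb C[[u,v,z]]^\Gamma$. In this case (2) and Lemma 3.1, applied to $\widetilde G$, finish the proof.

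*A Fano filtration.* Otherwise give $z$ the positive weight
$$\max_{a_i\ne0}\ \frac{d-\deg g_i}{\operatorname{ord}a_i},$$
and rescale all weights to be integers. The initial form of $\Phi$ is
$$\Phi_0=f+\sum_ic_iz^{e_i}g_i,$$
with $e_i>0$ and not all $c_i$ zero. The weight filtration on $R$ is $G$-stable and finitely generated, and its graded ring is $S=\mathbb C[x,z]/(\Phi_0)$.

The Cartier divisor $z=0$ in $\operatorname{Spec}S$ has rational singularities. By Elkik's theorem [El], so does $\operatorname{Spec}S$ near the vertex, and hence everywhere by the grading. So we have a Fano filtration.

*The Tjurina number drops.* Each $R_{y,\ell}/(\tau)$ is a formal slice transverse to the $\mathbb G_m$-orbit of a point $p\ne0$ of $\operatorname{Spec}S$. Any two such slices are isomorphic, since each is identified with the functions at $p$ killed by the Euler vector field.

If $z(p)=0$, then $\operatorname{Spec}S$ is smooth at $p$, because its divisor $z=0$ is smooth there. If $z(p)\ne0$, the slice is a germ of the surface
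$$f_1:=f+\sum c_ig_i=0.$$
The forms of highest weight in the $\partial_if_1$ are the $\partial_if$. So $W$ spans the algebra $\mathbb C[x]/(f_1,\partial_1f_1,\partial_2f_1,\partial_3f_1)$. The nonzero element
$$d\cdot f_1-\sum_iw_ix_i\partial_if_1=\sum_ic_i(d-\deg g_i)g_i$$
of $W$ vanishes in this algebra. Its dimension is therefore less than $m$.

Thus each $R_{y,\ell}/(\tau)$ has Tjurina number less than $m$. By induction every $b(R_{y,\ell},G_{y,\ell})$ is finite, and Theorem 5.1 applies. ∎

**Lemma 6.2.** *Let $x$ be a closed point of a klt threefold $X$. Then $\widehat{\mathcal O}_{X,x}=R^G$ for a local pair $(R,G)$ that has a Fano filtration and in which $G$ acts freely in codimension one.*

*Proof.* We use two known results.

- There is a projective birational morphism $X_1\to X$ from a normal variety, which is an isomorphism away from $x$ and whose fibre over $x$ is a prime divisor $D$, such that $(X_1,D)$ is plt and $-D$ is relatively ample [Xu, Lemma 1]. Such a divisor is called a *Kollár component*.
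- The graded ring associated with the valuation of a Kollár component is finitely generated, and its spectrum is a klt cone. See [LX, §2.4], [LZ, Propositions 2.9, 2.10] or [Zh, Proposition 3.4].

Shrink $X$ and let $X'\to X$ be the index-one cover at $x$, with cyclic group $G$. It is Gorenstein and klt, and it has a unique point $x'$ above $x$.

Normalize $X_1$ in $X'$, and let $D'$ be the reduced preimage of $D$. The resulting pair is plt [KM, 5.20], so $D'$ is normal [KM, 5.51]. As the fibre over $x'$, it is connected. So $D'$ is a $G$-invariant Kollár component.

Filter $\mathcal O=\mathcal O_{X',x'}$ by $\operatorname{ord}_{D'}$. The extended Rees algebra $\mathcal R_0$ is finitely generated because $-D'$ is relatively ample. The ring $S=\mathcal R_0/(t)$ is klt, so it is Cohen–Macaulay with rational singularities. Hence $\mathcal R_0$ is normal and Cohen–Macaulay.

Since $t$ is a prime element, $\operatorname{Cl}\mathcal R_0\cong\operatorname{Cl}\mathcal O[t^{\pm1}]$. The canonical class of $\mathcal R_0$ is therefore trivial. So $\mathcal R_0$ and $S$ are Gorenstein. Take $R=\widehat{\mathcal O}$ with the induced filtration, which has the same graded ring $S$. ∎

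*Proof of Theorem B.* Take $(R,G)$ from Lemma 6.2. By (2), it suffices to show $b(R,G)<\infty$. Every local model satisfies the hypothesis of Proposition 6.1, with $z=\tau$. So the right side of the inequality in Theorem 5.1 is finite. ∎

## 7. Proof of Theorem A

The condition $N\in\operatorname{add}M$ says that the composition map
$$\operatorname{Hom}(M,N)\otimes\operatorname{Hom}(N,M)\to\operatorname{End}N$$
is surjective. It can therefore be checked on completions at closed points.

### 7.1. The klt case

Outside a finite set $Z$, a klt threefold has quotient singularities [GKKP, Proposition 9.3]. By Artin approximation, $X\setminus Z$ is covered by finitely many étale maps $W/H\to X$, where $W$ is smooth and the finite group $H$ acts freely in codimension one.

Only finitely many points of each $W$ have a stabilizer fixing no nonzero cotangent vector. Add their images to $Z$, and remove the preimage of $Z$ from each $W$.

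Let $M$ be modifying and let $M_W$ be its reflexive pullback to $W$. By the descent used in (2) and by Lemma 3.1(b), $M_W$ is an equivariant vector bundle.

Suppose $w\in W$ lies over $x$, and let $N$ also be modifying. Then $\widehat N_x\in\operatorname{add}\widehat M_x$ exactly when every irreducible $H_w$-constituent of the fibre $N_W(w)$ occurs in $M_W(w)$.

These fibre representations are constant on each connected component of the locus with a given stabilizer. There are finitely many such components. Choose a closed point in each, and add its image to $Z$.

We obtain a finite set $Z'$, independent of $M$ and $N$, such that
$$N\in\operatorname{add}M\iff\widehat N_x\in\operatorname{add}\widehat M_x\ \text{ for all }x\in Z'.$$
Hence $\sum_{x\in Z'}n(\operatorname{End}\widehat M_x)$ increases at each strict inclusion in a chain. It is bounded by Theorem B.

### 7.2. The general case

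A variety of klt type has a small projective $\mathbb Q$-factorialization $\pi:X'\to X$, and $X'$ is klt [BCHM, Corollary 1.4.3]. Since $\dim X=3$, the map $\pi$ is an isomorphism except over finitely many points, whose fibres are curves.

Given the chain $(M_i)$, put $\mathcal M_i=(\pi^*M_i)^{**}$ and $\mathcal D_i=\mathcal End(\mathcal M_i)$. Fix a point $x$ whose fibre $C$ is a curve, and work on
$$Y=X'\times_X\operatorname{Spec}\widehat{\mathcal O}_{X,x}.$$
Coherent sheaves on $Y$ have no cohomology above degree one.

The sheaf $\mathcal D_i$ has depth at least two along $C$, and $Y\setminus C$ is the punctured spectrum of $\widehat{\mathcal O}_{X,x}$. Hence $H^0(Y,\mathcal D_i)=\operatorname{End}\widehat M_{i,x}$. Also, for every finite set $Z$ of closed points of $C$,
$$H^1(Y\setminus Z,\mathcal D_i)\hookrightarrow H^1(Y\setminus C,\mathcal D_i)=0.$$
As in Step 5 of Theorem 5.1, it follows that $\mathcal D_i$ is maximal Cohen–Macaulay along $C$.

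So the $\mathcal M_i$ are modifying on every affine open subset of $X'$. Apply §7.1 to a finite affine cover. After discarding finitely many terms, all $\mathcal M_i$ have the same additive closure locally. The sheaves of algebras $\mathcal D_i$ are then Morita equivalent.

It remains to bound $n(\operatorname{End}\widehat M_{i,x})$ at the finitely many points $x$ above. We use Van den Bergh's construction [V1].

Choose an ample line bundle $\mathcal L$ on $Y$ generated by two sections. This is possible because $\dim C=1$. Generators of $H^1(\mathcal D_i\otimes\mathcal L^{-1})$ define an extension of right $\mathcal D_i$-modules
$$0\to\mathcal D_i^{\,r}\to\mathcal P_i\to\mathcal D_i\otimes\mathcal L\to0.$$
Put $\mathcal T_i=\mathcal D_i\oplus\mathcal P_i$. It is locally projective, so $\operatorname{Ext}^{\ge2}(\mathcal T_i,-)=0$.

By construction, and since $H^1(\mathcal D_i)=0$, we have $\operatorname{Ext}^1(\mathcal T_i,\mathcal D_i)=0$. The same holds with $\mathcal D_i\otimes\mathcal L$ in place of $\mathcal D_i$, as it is a quotient of $\mathcal D_i^2$. Hence $\operatorname{Ext}^1(\mathcal T_i,\mathcal T_i)=0$.

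The Koszul sequences of the two sections show that $\mathcal T_i$ generates all $\mathcal D_i\otimes\mathcal L^k$. So $\mathcal T_i$ is a tilting object, and $\operatorname{End}\mathcal T_i$ is derived equivalent to $\mathcal D_i$.

Thus $n(\operatorname{End}\mathcal T_i)$ is independent of $i$. The algebra $\operatorname{End}\widehat M_{i,x}$ is a corner of $\operatorname{End}\mathcal T_i$, which gives the required bound. The chain is therefore eventually constant.

Finally, $A$ is Cohen–Macaulay, so $A$ itself is modifying. Enlarging it, or any other modifying module, leads to a maximal one after finitely many steps. ∎

## 8. Proof of Theorem C

Suppose an affine normal Gorenstein threefold $\operatorname{Spec}A$ has a maximal modifying module $M$. For any modifying $N$, the module $\operatorname{Hom}_A(M,N)$ is partial tilting over $\operatorname{End}_AM$ [IW1, §1.4]. Its endomorphism ring is $\operatorname{End}_AN$ [IR, Proposition 2.4]. Completing at a closed point $x$ and applying (1) gives
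$$n(\operatorname{End}\widehat N_x)\le n(\operatorname{End}\widehat M_x).$$
It therefore suffices to find modifying modules for which the left side is unbounded.

Let $P$ be a smooth projective surface, $\Gamma$ a finite group acting freely in codimension one, and $L$ a linearized ample line bundle. For an equivariant bundle $V$ put
$$M(V)=\bigoplus_{k\in\mathbb Z}H^0(P,V\otimes L^k)^\Gamma,\qquad A=M(\mathcal O_P).$$
The $A$-module $M(V)$ is reflexive, and $\operatorname{Hom}_A(M(V),M(V'))=M(V^\vee\otimes V')$. These modules are maximal Cohen–Macaulay away from the vertex. Computing local cohomology at the vertex shows that $M(V)$ is modifying exactly when
$$H^1(P,V^\vee\otimes V\otimes L^k)^\Gamma=0\quad\text{for all }k.\tag{14}$$

**The Kummer cone.** Let $P$ be the Jacobian of a genus two curve, $\Gamma=\{\pm1\}$, and $L=\mathcal O(2\Theta)$. Linearize $L$ as the pullback of the hyperplane bundle of the quartic $P/\Gamma\subset\mathbb P^3$. Then $\operatorname{Spec}A$ is the cone over this quartic. It is a log canonical hypersurface, canonical away from the vertex.

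For odd $m\ge1$ put $V_m=[m]_*L$, a bundle of rank $m^4$. Then $[m]^*V_m=\bigoplus_{p\in P[m]}t_p^*L$. Since $t_p^*L\cong L$ only for $p\in P[2]$, adjunction gives
$$\operatorname{Ext}^i(V_m,V_m)\cong H^i(\mathcal O_P).$$
The scalar map $H^1(\mathcal O_P)\to\operatorname{Ext}^1(V_m,V_m)$ is split injective by the trace, so it is an equivariant isomorphism. The involution acts on $H^1(\mathcal O_P)$ by $-1$, so there are no invariants.

Now suppose $m\ne m'$ or $k\ne0$. The pullback of $V_m^\vee\otimes V_{m'}\otimes L^k$ by $[mm']$ is a sum of line bundles numerically equivalent to
$$(m^2-m'^2+km^2m'^2)\,L.$$
The coefficient is nonzero. These line bundles are therefore ample or anti-ample, and they have no $H^1$. So (14) holds for every finite sum of the $V_m$.

The same computation shows that $\operatorname{End}_AM(V_m)$ is non-negatively graded, with $\mathbb C$ in degree zero. The completions of the $M(V_m)$ at the vertex are thus indecomposable. Their ranks are distinct, so $A$ has no MMA.

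**An isolated singularity.** Let $P$ be the quotient of the bidisc by a torsion-free irreducible cocompact lattice $\Pi\subset\mathrm{PSL}_2(\mathbb R)^2$. Take $\Gamma=1$ and $L=\omega_P$, which is ample.

Every connected finite étale cover $P'$ of $P$ has $H^1(\mathcal O_{P'})=0$ [MS]. By Kodaira vanishing and Serre duality, $H^1(\omega_{P'}^k)=0$ for all $k$. In particular $A$ is Cohen–Macaulay with $\omega_A\cong A(1)$. So $A$ is Gorenstein, and it is smooth away from the vertex.

Each representation $\sigma$ of $\Pi$ with finite image gives a flat bundle $V_\sigma$, which becomes trivial on some $P'$. Hence (14) holds for $V_\sigma$. The algebra $\operatorname{End}_AM(V_\sigma)$ is non-negatively graded, with $\operatorname{End}_\Pi(\sigma)$ in degree zero.

The group $\Pi$ is infinite and residually finite. So $\sigma$ can have arbitrarily many distinct irreducible constituents, and $A$ has no MMA. ∎

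## References

- [BCHM] C. Birkar, P. Cascini, C. Hacon, J. McKernan, *Existence of minimal models for varieties of log general type*, J. Amer. Math. Soc. 23 (2010).
- [Br] N. Broomhead, *Dimer models and Calabi–Yau algebras*, Mem. Amer. Math. Soc. 215 (2012).
- [CS] X. Chen, S. Sun, *Algebraic tangent cones of reflexive sheaves*, arXiv:1808.02172.
- [El] R. Elkik, *Singularités rationnelles et déformations*, Invent. Math. 47 (1978).
- [GKKP] D. Greb, S. Kebekus, S. Kovács, T. Peternell, *Differential forms on log canonical spaces*, Publ. Math. IHÉS 114 (2011).
- [Hi] Y. Hirano, *Equivariant noncommutative crepant resolutions and G-maximal modifying modules*, arXiv:2610.11708.
- [HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.
- [HR] D. Happel, C. M. Ringel, *Tilted algebras*, Trans. Amer. Math. Soc. 274 (1982).
- [IR] O. Iyama, I. Reiten, *Fomin–Zelevinsky mutation and tilting modules over Calabi–Yau algebras*, Amer. J. Math. 130 (2008).
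- [IW1] O. Iyama, M. Wemyss, *Maximal modifications and Auslander–Reiten duality for non-isolated singularities*, Invent. Math. 197 (2014); arXiv:1007.1296.
- [IW2] O. Iyama, M. Wemyss, *Singular derived categories of Q-factorial terminalizations and maximal modification algebras*, Adv. Math. 261 (2014); arXiv:1108.4518.
- [KM] J. Kollár, S. Mori, *Birational Geometry of Algebraic Varieties*, Cambridge, 1998.
- [KO] S. Kuleshov, D. Orlov, *Exceptional sheaves on del Pezzo surfaces*, Izv. Math. 44 (1995).
- [La] S. Langton, *Valuative criteria for families of vector bundles on algebraic varieties*, Ann. of Math. 101 (1975).
- [LMB] G. Laumon, L. Moret-Bailly, *Champs algébriques*, Springer, 2000.
- [LX] C. Li, C. Xu, *Stability of valuations and Kollár components*, arXiv:1604.05398.
- [LZ] Y. Liu, Z. Zhuang, *On the sharpness of Tian's criterion for K-stability*, arXiv:1903.04719.
- [MS] Y. Matsushima, G. Shimura, *On the cohomology groups attached to certain vector valued differential forms on the product of the upper half planes*, Ann. of Math. 78 (1963).
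- [Ni] F. Nironi, *Grothendieck duality for Deligne–Mumford stacks*, arXiv:0811.1955.
- [NV] A. Nordskova, M. Van den Bergh, *NCCRs of cones over del Pezzo surfaces*, arXiv:2604.11319.
- [OT] *Optimal algebraic tangent cone of torsion-free sheaves via valuations*, arXiv:2602.01112.
- [To] B. Toën, *Théorèmes de Riemann–Roch pour les champs de Deligne–Mumford*, K-Theory 18 (1999).
- [V1] M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).
- [V2] M. Van den Bergh, *Non-commutative crepant resolutions*, in *The Legacy of Niels Henrik Abel*, Springer, 2004.
- [V3] M. Van den Bergh, *Non-commutative crepant resolutions, an overview*, arXiv:2207.09703.
- [Vi] A. Vistoli, *Intersection theory on algebraic stacks and on their moduli spaces*, Invent. Math. 97 (1989).
- [Wa] K. Watanabe, *Rational singularities with k\*-action*, in *Commutative Algebra (Trento, 1981)*, Dekker, 1983.
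- [Xu] C. Xu, *Finiteness of algebraic fundamental groups*, Compos. Math. 150 (2014).
- [Zh] Z. Zhuang, *Stability of klt singularities*, arXiv:2307.10525.
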